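# Twisted triple product integrals and zeros of Rankin–Selberg *L*-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Biró expressed a spectral average of triple product integrals of weights $0$ and $1/2$ through a Rankin–Selberg $L$-function of level one. We extend his formula to arbitrary congruence subgroups, with no parity condition and with an arbitrary rational twist. In level one we show that the test function need not be holomorphic. As an application, every $GL(2)\times GL(2)$ Rankin–Selberg $L$-function over $\mathbf Q$, whatever its conductor, has infinitely many zeros on the critical line.

## 1. Introduction

**1.1. Triple product integrals of weights 0 and 1/2.** Let $u$ be a Maass cusp form of weight $0$, $\vartheta$ a unary theta series and $F$ a Maass form of weight $1/2$. For Hecke eigenforms, $|(u\vartheta,F)|^2$ is essentially the central value of a $GL(3)\times GL(2)$ $L$-function; see [B, Proposition 1.1].

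Biró [B, Theorem 1.1] averaged $(u_1\vartheta,F)\overline{(u_2\vartheta,F)}$ over $F$ with a test function $\chi$. He obtained an integral of the Rankin–Selberg $L$-function of $u_1$ and $u_2$ against a Wilson function transform of $\chi$. He assumes that the forms have level one, that they have the same parity, and that $\chi$ is holomorphic in a sufficiently wide strip. The case $u_1=u_2$ is close to the formulas of Motohashi type in [H-K], [Kw1] and [Kw2], which do not cover two different forms.

We remove the first two assumptions and add a twist. In level one we also remove the third. The twist can be adapted to any conductor, and this leads to the application to zeros.

**1.2. Notation.** Write $e(x)=e^{2\pi ix}$, $\Gamma(X\pm Y)=\Gamma(X+Y)\Gamma(X-Y)$ and $d\mu_z=y^{-2}dx\,dy$. The letter $A$ denotes a constant which may be taken arbitrarily large.

Fix an integer $N\ge1$, a function $\omega:(\mathbf Z/N\mathbf Z)^2\to\mathbf C$ and a rational number $r>0$. Write $Nr=q_1/q_2$ in lowest terms and put $q=Nq_1q_2$. For $\mu,\nu$ modulo $2q$ let
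$$\vartheta_\mu(z)=y^{1/4}\sum_{m\equiv\mu\ (2q)}e\Big(\frac{m^2z}{4q}\Big),\qquad C_{\mu\nu}=\frac1N\sum_{d\bmod N}\omega\Big(\frac{\mu-\nu}{2q_1},d\Big)e\Big(\frac{d(\mu+\nu)}{2q_2N}\Big),$$
where $C_{\mu\nu}=0$ unless $2q_1\mid\mu-\nu$ and $2q_2\mid\mu+\nu$.

Let $\Gamma\subset\Gamma(4q)$ be a congruence subgroup, and let $\iota$ be the index of its image in $PSL(2,\mathbf Z)$. Let $u_1,u_2$ be Maass cusp forms of weight $0$ for $\Gamma$, with eigenvalues $\frac14+t_j^2$. Any two forms on congruence subgroups are admissible, since $\Gamma$ can be shrunk. By [Ki] we have $|\mathrm{Im}\,t_j|\le7/64$. For $\gamma\in SL(2,\mathbf Z)$ write
$$u_j(\gamma z)=\sum_{m\ne0}\rho_{j,\gamma}(m)\sqrt y\,K_{it_j}(2\pi|m|y)e(mx),$$
where $m$ runs over rationals of bounded denominator. The Rankin–Selberg coefficients are
$$\alpha(n)=\frac1{[SL(2,\mathbf Z):\Gamma]}\sum_{\gamma\in\Gamma\backslash SL(2,\mathbf Z)}\ \sum_{\substack{l\in\mathbf Z\setminus\{0\}\\ l^2m=n}}\omega\big((0,l)\gamma^{-1}\big)\rho_{1,\gamma}(m)\overline{\rho_{2,\gamma}(m)}.$$
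The standard bound $\sum_{|m|\le X}|\rho_{j,\gamma}(m)|^2\ll X$ gives $\sum_{|n|\le X}|\alpha(n)|\ll X$.

The $\vartheta_\mu$ have weight $1/2$ and the theta multiplier on $\Gamma$. In the corresponding $L^2$-space let $F_j$ be an orthonormal basis of the discrete spectrum, with eigenvalues $\frac14+T_j^2$. Let $E_{\mathfrak a,t}$ be the Eisenstein series at $\frac12+it$ attached to a singular cusp $\mathfrak a$. With $(f,g)=\int_{\Gamma\backslash\mathbb H}f\bar g\,d\mu$, put
$$\mathcal S(\chi)=\frac1\iota\sum_{\mu,\nu}C_{\mu\nu}\Big(\sum_j\chi(T_j)(u_1\vartheta_\mu,F_j)\overline{(u_2\vartheta_\nu,F_j)}+\sum_{\mathfrak a}\int_{\mathbf R}\chi(t)(u_1\vartheta_\mu,E_{\mathfrak a,t})\overline{(u_2\vartheta_\nu,E_{\mathfrak a,t})}\frac{dt}{4\pi}\Big).$$

For $x>0$ define the Bessel kernels
$$B_j(x)=\frac{\pi i}{\sinh\pi t_j}\big(J_{2it_j}-J_{-2it_j}\big)(4\pi\sqrt x),\qquad B_j(-x)=4\cosh(\pi t_j)K_{2it_j}(4\pi\sqrt x),$$
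by continuity if $t_j=0$. Our integral transform is given by
$$M(t)=\frac{t\tanh2\pi t}{4\pi^{3/2}}\,\frac{\Gamma(\frac14-it\pm it_1)\Gamma(\frac14+it\pm it_2)}{\Gamma(\frac34\pm it)},\qquad G_\chi(v)=\int_{\mathbf R}\chi(t)M(t)v^{2it}dt,$$
$$\mathcal K_\chi(n)=\int_{\mathbf R}B_1(-nx^2)\,B_2\big(-n(1-x)^2\big)\,G_\chi\Big(\Big|\frac x{1-x}\Big|\Big)\frac{dx}{\sqrt{|x(1-x)|}}.\tag{1.1}$$

**1.3. The main results.** As in [B], condition $C_\beta$ means that $\chi$ is even, holomorphic for $|\mathrm{Im}\,t|<\beta$, and $O_A(e^{\pi|t|}(1+|t|)^{-A})$ there for every $A$.

**THEOREM 1.1.** *If $\chi$ satisfies $C_\beta$ for some $\beta>1/2$, then*
$$r^{-1/2}\mathcal S(\chi)=4\,\omega(0,0)\cosh(\pi t_1)\frac{(u_1,u_2)}{\iota}\,G_\chi(1)+\sum_{n\ne0}\alpha(n)\mathcal K_\chi(rn).\tag{1.2}$$
*Both sides converge absolutely.*

**THEOREM 1.2.** *Let $u_1,u_2$ be forms for $SL(2,\mathbf Z)$, and let $N=r=1$, $\omega=1$. Then only real $T_j$ contribute to $\mathcal S(\chi)$, and (1.2) holds for every even $\chi$ on $\mathbf R$ such that $\chi(t)/\cosh\pi t$ is a Schwartz function. Here the last sum means*
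$$\lim_{X\to\infty}\sum_{n\ne0}\alpha(n)\mathcal K_\chi(n)\Psi(n/X),$$
*for any $\Psi\in C_c^\infty(\mathbf R)$ equal to $1$ near $0$.*

In particular $\chi$ may have compact support.

**1.4. Discussion of the main results.**

**REMARK 1.1.** For $N=r=1$, $\omega=1$, the matrix $C$ is the $2\times2$ identity. The spectral side of [B, Theorem 1.1] is then $3\mathcal S(\chi)$, formed with the pair $(\overline{u_2},\overline{u_1})$. Indeed, the Fricke involution changes $\vartheta_0(z)u(4z)$ into $\vartheta_0(z)u(z)$, the group $\Gamma_0(4)$ has index $6$, and $\mu=0,1$ contribute equally by Schur's lemma. So Theorem 1.1 evaluates Biró's sum for all of his test functions.

**REMARK 1.2.** Let $u_j$ be Hecke eigenforms for $\Gamma_0(N)$ with characters $\psi_j$, and take
$$\omega(c,d)=1_{N\mid c}\,\psi_1\overline{\psi_2}(d).\tag{1.3}$$
Then $L^\pm(S)=\sum_{n>0}\alpha(\pm n)n^{-S}$ is a constant multiple of
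$$L(2S,\psi_1\overline{\psi_2})\sum_{m>0}\rho_{1,1}(\pm m)\overline{\rho_{2,1}(\pm m)}m^{-S}.$$
By (3.2) and (5.1), the functions $\widetilde{\mathcal K}^\pm(S)=\int_0^\infty\mathcal K_\chi(\pm x)x^{S-1}dx$ are holomorphic and bounded in a strip containing $\frac12\le\mathrm{Re}\,S\le1$. Mellin inversion turns the last sum in (1.2) into a residue at $S=1$ plus
$$\sum_\pm\lim_{\epsilon\to0+}\frac1{2\pi i}\int_{(1/2)}L^\pm(S)\,r^{-S}\,\widetilde{\mathcal K}^\pm(S)e^{\epsilon S^2}dS.$$
This is the shape of Biró's formula, with the twist $r^{-S}$.

**REMARK 1.3.** The basic fact, that a product of two unary theta series can be unfolded, comes from Biró's work and from Nelson [Nel1], [Nel2]. Our use of an automorphic kernel follows [B]. For $N=1$ the matrix $C$ is an Atkin–Lehner involution from the theory of Jacobi forms [E-Z].

**1.5. Statement of the theorem on zeros.**

**THEOREM 1.3.** *Let $\pi_1,\pi_2$ be any unitary cuspidal automorphic representations of $GL(2)$ over $\mathbf Q$, and let $\epsilon>0$. For every sufficiently large $T$, the function $L(s,\pi_1\times\tilde\pi_2)$ has a zero $\frac12+it$ of odd order with $T\le t\le(1+\epsilon)T$. If its conductor $Q$ is a square, there is such a zero with $T\le t\le T+\epsilon T^{2/3}$.*

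The conductor is a square, for example, when the two levels are coprime. Hardy's theorem on $\zeta(s)$ has well-known analogues in degree two; see [M-S-R] and its references. The published results in higher degree known to us concern families, as in [C-K-L-T]. The exponent $2/3$ is the one in Iwaniec's fourth moment of $\zeta$ in short intervals [I]. We do not obtain a positive proportion of the zeros.

**1.6. Outline of the proofs.** Poisson summation writes $\sum C_{\mu\nu}\vartheta_\mu(z)\overline{\vartheta_\nu(w)}$ as a sum over $\mathbf Z^2$, and unfolding gives (1.2). We compute the kernel by a Poisson integral.

The same unfolding, with a translation in place of the automorphic kernel, identifies sums of Rankin–Selberg coefficients against $e(-2\sqrt{rn})$ with matrix coefficients of the metaplectic group. We bound these in two ways. For fixed $r$ we use a differential equation, as in Ratner [Ra]. For varying $r$ we average along horocycles, in the spirit of Margulis's thickening argument and of [V]. Test vectors concentrated in the Kirillov model are used as in [V] and [B-J-N].

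The first bound gives the convergence needed in Theorem 1.2. Taking $r$ equal or close to $Q^{-1/2}$, we also find that Hardy's function $Z(t)$ has bounded weighted mean values. The corresponding means of $|Z(t)|$ tend to infinity, and Theorem 1.3 follows.

**1.7. Structure of the paper.** Sections 2 and 3 contain preliminaries. Section 4 treats the matrix coefficients, and Section 5 proves the theorems. Two lemmas on $\mathcal K_\chi$, independent of Sections 4 and 5, are deferred to Section 6.

## 2. Automorphic preliminaries

**2.1. The Weil representation.** Put
$$\mathbf a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\quad\mathbf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad\bar{\mathbf n}(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad\mathbf w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
We lift the three one-parameter groups continuously to the double cover $Mp$ of $SL(2,\mathbf R)$, and fix a lift of $\mathbf w$. Let $\mathsf A,\mathsf X,\mathsf Y$ generate $\mathbf a(e^s),\mathbf n(s),\bar{\mathbf n}(s)$.

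On an irreducible unitary representation, the Casimir element $\mathsf A^2+\mathsf A+\mathsf Y\mathsf X$ acts by a scalar $-\lambda$. If the representation is genuine, then
$$\lambda\ge3/16\quad\text{or}\quad\lambda\le-5/16.\tag{2.1}$$
Indeed, either a weight $\pm\frac12$ occurs, which forces $\lambda\ge3/16$, or there is an extreme weight $\pm k$ with $k\in\{\frac32,\frac52,\dots\}$ and $\lambda=\frac k2(1-\frac k2)$.

The Weil representation $R$ acts on Schwartz functions by
$$R(\mathbf n(b))\phi(x)=e(bx^2)\phi(x),\qquad R(\mathbf a(y))\phi(x)=y^{1/4}\phi(y^{1/2}x),$$
and $R(\mathbf w)\phi$ is a constant multiple of $\hat\phi(x)=\int\phi(\xi)e(2x\xi)d\xi$. The functions
$$\vartheta^\phi_\mu(g)=\sum_{m\equiv\mu\ (2q)}(R(g)\phi)\Big(\frac m{2\sqrt q}\Big)$$
on $Mp$ are left invariant under the standard lift of $\Gamma(4q)$. Define the Wigner transform
$$\Phi_{\phi_1,\phi_2}(c,d)=\int_{\mathbf R}\phi_1\Big(\frac{p+c}2\Big)\overline{\phi_2\Big(\frac{p-c}2\Big)}e(pd)\,dp.$$
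One checks on the generators that $\Phi_{R(g)\phi_1,R(g)\phi_2}(v)=\Phi_{\phi_1,\phi_2}(vg)$.

**LEMMA 2.1.** *We have*
$$\sum_{\mu,\nu}C_{\mu\nu}\vartheta_\mu^{\phi_1}(g)\overline{\vartheta_\nu^{\phi_2}(g)}=\sqrt r\sum_{v\in\mathbf Z^2}\omega(v)\Phi_{\phi_1,\phi_2}(\sqrt r\,vg),\tag{2.2}$$
$$\sum_\mu|\vartheta_\mu^\phi(g)|^2=\sqrt q\sum_{v\in\mathbf Z^2}\Phi_{\phi,\phi}(\sqrt q\,vg).\tag{2.3}$$
*The operator norm of $C$ is at most $N\max|\omega|$.*

*Proof.* We may take $g=1$. The left side of (2.2) is
$$\frac1N\sum_{d\bmod N}\ \sum_{c,p\in\mathbf Z}\omega(c,d)\,e\Big(\frac{dp}N\Big)\phi_1\Big(\frac{q_2p+q_1c}{2\sqrt q}\Big)\overline{\phi_2\Big(\frac{q_2p-q_1c}{2\sqrt q}\Big)}.$$
Apply Poisson summation in $p$ and use $q_1/\sqrt q=\sqrt q/(Nq_2)=\sqrt r$. Formula (2.3) is the case $(N,\omega,r)=(1,1,q)$. If $C_{\mu\nu}\ne0$, each index determines the other modulo $2q_1q_2$. So every row and column has at most $N$ nonzero entries. ∎

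We let $Mp$ act on automorphic functions by right translation, and $\langle\,,\rangle$ denotes the inner product for the invariant probability measure. We shall use Siegel's formula: the mean of $\sum_{v\ne0}\Phi(vg)$ over $SL(2,\mathbf Z)\backslash SL(2,\mathbf R)$ is $\int_{\mathbf R^2}\Phi$.

**2.2. The spectrum in level one.**

**LEMMA 2.2.** *Let $q=1$, and let $f$ be a smooth cusp form on $SL(2,\mathbf Z)\backslash SL(2,\mathbf R)$. Then $f\vartheta_\mu^\phi$ has no spectral component with $3/16\le\lambda<1/4$.*

*Proof.* Consider the square integrable pairs of functions that transform like $(\vartheta_0^\phi,\vartheta_1^\phi)$. Their weights are congruent to $\frac12$ modulo $2$. A component with $\lambda$ in the stated range therefore contains weight $\frac12$ or has highest weight $-\frac32$. The latter is impossible, since $\Gamma_0(4)$ has no holomorphic cusp forms of weight $3/2$.

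The pairs of weight $\frac12$ correspond to Kohnen's plus space. Its residual spectrum is spanned by the theta series. Its cusp forms have real spectral parameters, because their Shimura lifts are Maass cusp forms of level one; see [K-S], [B-M] and [D-I-T]. So the only component in question is spanned by the pairs $(\vartheta_0^{\phi'},\vartheta_1^{\phi'})$. Finally $\sum_\mu\langle f\vartheta_\mu^\phi,\vartheta_\mu^{\phi'}\rangle=0$ by (2.2), unfolding and cuspidality. ∎

**2.3. Kirillov models and Rankin–Selberg $L$-functions.** Let $\pi_1,\pi_2$ be cuspidal, with Hecke eigenvalues $\lambda_j(m)$ and central characters given by Dirichlet characters $\psi_j$. We use the following standard facts; see [J-L].

The Kirillov model of $\pi_{j,\infty}$ contains $C_c^\infty(\mathbf R^\times)$ and has the invariant norm $\|W\|^2=\int|W(y)|^2dy/|y|$. In it $(\mathbf n(x)\mathbf a(y)W)(m)=e(mx)W(my)$, and $\mathsf Y$ acts by a differential operator of order two.

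Let $N$ be a high power of the product of the ramified primes. For every smooth vector $W$,
$$f_j(g)=\sum_{m\ne0,\ (m,N)=1}\lambda_j(|m|)\,|m|^{-1/2}(gW)(m)\tag{2.4}$$
is a cusp form for $\Gamma_0(N)$ with character $\psi_j$. Its $L^2$-norm is proportional to $\|W\|$, and its supremum is bounded by a Sobolev norm of $W$. At the other cusps it has similar expansions, with coefficients that are independent of $W$ and bounded in mean square.

Define $b(n)$ by
$$L_N(s)=\sum_{n\ge1}b(n)n^{-s}=\sum_{(lm,N)=1}\frac{\psi_1\overline{\psi_2}(l)\,\lambda_1(m)\overline{\lambda_2(m)}}{(l^2m)^s}.$$
This is $L(s,\pi_1\times\tilde\pi_2)$ without its Euler factors at $N$. It has polynomial growth in vertical strips, it has no pole except possibly at $s=1$, and $\sum_{n\le X}|b(n)|\ll X$.

We also need
$$\sum_p|b(p)|^2/p=\infty.\tag{2.5}$$
To see this, put $\Pi_j=1\boxplus\mathrm{Ad}\,\pi_j$, which is automorphic by [G-J]. Then $L(s,\Pi_1\times\Pi_2)$ has a pole at $1$, since it contains $\zeta(s)$ and its other factors do not vanish there [Sh]. By the bound $7/64$ of [Ki], its logarithm is $\sum_p|b(p)|^2p^{-s}+O(1)$ for $s>1$.

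## 3. Preliminaries on special functions

**3.1. Bessel functions.** Let $W_j(z)=\sqrt yK_{it_j}(2\pi|m|y)e(mx)$. We have the classical formula
$$\int_{\mathbf R}W_j(-1/z)e(-\eta x)\,dx=B_j(m\eta)\sqrt y\,K_{it_j}(2\pi|\eta|y),\tag{3.1}$$
valid as an improper integral for $\eta\ne0$, and hence as an $L^2$ Fourier transform. It follows from the corresponding integral for $I_{\pm it_j}$ in [Ni].

We have $B_j(x)\ll|x|^{-1/8}$, with an additional factor $e^{-4\pi\sqrt{|x|}}$ if $x<0$. Hence
$$\mathcal K_\chi(n)\ll|n|^{-1/4}\sup|G_\chi|,\quad\text{with an additional factor }e^{-4\pi\sqrt n}\text{ if }n>0.\tag{3.2}$$

Hankel's expansion, which may be differentiated termwise, gives for real $y\ne0$
$$B_j\Big(\frac{y^2}{16\pi^2}\Big)=h_j^0(y)+\sum_\pm e^{\pm iy}h_j(\pm y),\qquad h_j(y)=e\Big(\frac{\mathrm{sgn}\,y}8\Big)|y|^{-1/2}p_j(1/y).\tag{3.3}$$
Here $p_j\in C_c^\infty(\mathbf R)$ is supported in $[-1,1]$, and $h_j^0(y)\ll|y|^{-1/4}$ is supported in $[-2,2]$. We also use
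$$\int_0^\infty y^{s-1}e^{-ay}K_{it}(ay)\,dy=\sqrt\pi\,(2a)^{-s}\frac{\Gamma(s\pm it)}{\Gamma(s+\frac12)}\qquad(\mathrm{Re}\,s>|\mathrm{Im}\,t|).\tag{3.4}$$

**3.2. The Selberg transform of weight 1/2.** For $z=x+iy$ and $w=x'+iy'$ put
$$\zeta=z-\bar w,\qquad u=\frac{|z-w|^2}{4yy'},\qquad H(z,w)=\Big(\frac{i|\zeta|}\zeta\Big)^{1/2}.$$
The Wigner transform of the Gaussians $y^{1/4}e(z\xi^2)$ and $y'^{1/4}e(w\xi^2)$ is
$$\Phi_{z,w}(c,d)=H(z,w)(1+u)^{-1/4}e\Big(-\frac{(cz+d)(c\bar w+d)}\zeta\Big).\tag{3.5}$$

Call $\chi$ a *Paley–Wiener function* if it is the Fourier transform of an even function in $C_c^\infty(\mathbf R)$. For such $\chi$ let
$$k(u)=\frac1{4\pi}\int_{\mathbf R}\chi(t)\varphi_t(u)\,t\tanh(2\pi t)\,dt,\qquad\varphi_t(u)=(1+u)^{1/4}F\big(\tfrac34+it,\tfrac34-it,1;-u\big).\tag{3.6}$$
Then $k$ is smooth and compactly supported [K]. By [B, Lemma 3.7 and the proof of Lemma 4.3], every eigenfunction $F$ of weight $1/2$ with parameter $t$ satisfies
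$$\int_{\mathbb H}k(u)\overline{H(z,w)}F(z)\,d\mu_z=\chi(t)F(w).\tag{3.7}$$

With $P_t(z)=(y/|z|^2)^{1/2+it}(z/|z|)^{-1/2}$ and $t$ real, we have
$$\overline{H(z,w)}\varphi_t(u)=\frac1\pi\int_{\mathbf R}\overline{P_t(z-\xi)}P_t(w-\xi)\,d\xi.\tag{3.8}$$
Indeed, both sides are eigenfunctions in $w$ with parameter $t$. They transform in the same way under the diagonal action of $SL(2,\mathbf R)$, and they equal $1$ at $z=w$. A regular radial eigenfunction is determined by its central value.

Finally, the case $\gamma=c=1$ of [B, Lemma 3.4] reads
$$\int_0^\infty F\big(\tfrac34+it,\tfrac34-it,1;-u\big)F\big(\tfrac12+it_1,\tfrac12-it_1,1;-u\big)du=\frac{\cosh\pi t_1}{\pi^{3/2}}\frac{\Gamma(\frac14+it\pm it_1)\Gamma(\frac14-it\pm it_1)}{\Gamma(\frac34\pm it)}.\tag{3.9}$$

## 4. Lemmas preparing the proofs of Theorems 1.2 and 1.3

We keep the notation of Section 2.3 and take $\omega$ as in (1.3). A family in $C_c^\infty$ is *bounded* if the supports lie in one compact set and each derivative is uniformly bounded. All functions denoted by $U$ or $V$, with or without indices, belong to bounded families, and the estimates are uniform over these families. For large $T$ and $1\le K\ll T^{1/3}$ put
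$$S_{K,T}(V)=\sum_{n\ge1}\frac{b(n)}n\,e(-2\sqrt{rn})\,V\Big(K\log\frac{\sqrt{rn}}T\Big).$$
Trivially $S_{K,T}(V)\ll1$.

**4.1. The test vectors.** A *$K$-bump* is a function equal to $K^{1/2}U(K\log|x|)$ on one half-line and to zero on the other. Given $U_1,U_2$, choose a real $U_0$ equal to $1$ on their supports. Define three $K$-bumps by
$$\hat\phi_1(x)=K^{1/2}U_1(K\log x),\quad\overline{\phi_2(-x)}=K^{1/2}U_2(K\log x),\quad W(-x^2)=(K/x)^{1/2}U_0(K\log x)$$
for $x>0$. Let $f_1,f_2$ be given by (2.4) with this $W$, and put
$$F_{1,\mu}=(\mathbf wf_1)\,\vartheta_\mu^{\phi_1},\qquad F_{2,\nu}=f_2\,\vartheta_\nu^{\phi_2}.$$
Both $\mathbf w^{-1}F_{1,\mu}$ and $F_{2,\nu}$ have the form $f\vartheta^\phi$, where $\phi$ and the Kirillov function of $f$ are $K$-bumps.

**LEMMA 4.1.** *For fixed $r$ and $0\le j\le3$ we have*
$$\|\mathsf A^jF_{1,\mu}\|+K^{-2}\|\mathsf X\mathsf A^jF_{1,\mu}\|\ll K^j,\qquad\|F_{2,\nu}\|+K^{-2}\|\mathsf YF_{2,\nu}\|\ll1.\tag{4.1}$$

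*Proof.* Conjugation by $\mathbf w$ sends $\mathsf A,\mathsf X$ to $-\mathsf A,-\mathsf Y$. In both models, $K^{-1}\mathsf A$ and $K^{-2}\mathsf Y$ preserve $K$-bumps. It is therefore enough to show $\|f\vartheta_\mu^\phi\|\ll1$ for products of the above form.

The function $\Phi_{\phi,\phi}(c,d)$ vanishes unless $c\ll1/K$, and it is $O((1+|d|/K)^{-3})$. By (2.3),
$$|\vartheta_\mu^\phi(g\,\mathbf a(K^{-2}))|^2\ll\sum_v(1+|vg|)^{-3}\ll\mathrm{ht}(g)^{1/2},$$
where $\mathrm{ht}(g)=\max_{\gamma\in SL(2,\mathbf Z)}\mathrm{Im}(\gamma gi)$.

Let $f'$ be a translate of $f$, with Kirillov function $W'$ and coefficients $\rho(m)$ at a given cusp. By Parseval's identity, its mass above height $Y\ge1$ in that cusp is
$$\ll\int_{SO(2)}\int_{\mathbf R^\times}|(\kappa W')(y)|^2\sum_{|m|\le|y|/Y}|\rho(m)|^2\,\frac{dy}{y^2}\,d\kappa\ll\frac{\|W'\|^2}Y\ll\frac1Y.$$
Summing over dyadic $Y$ gives $\int|f'|^2\,\mathrm{ht}^{1/2}\ll1$. ∎

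**4.2. An expression for the matrix coefficient.**

**LEMMA 4.2.** *Let $\epsilon_1,\epsilon_2\ll1/T$. Uniformly for $r$ in a compact subset of $(0,\infty)$,*
$$\sum_{\mu,\nu}C_{\mu\nu}\big\langle\mathbf a(T)\mathbf n(\epsilon_1)F_{1,\mu},\,\mathbf a(T^{-1})\bar{\mathbf n}(\epsilon_2)F_{2,\nu}\big\rangle=\frac{c_NK}{\sqrt r}S_{K,T}\Big(U_1*U_2+\frac{K^2}TV_1\Big)+O(T^{-A}).$$
*Here $c_N\ne0$ is a constant and $V_1$ lies in a bounded family.*

*Proof.* Put $\phi_1'=R(\mathbf n(\epsilon_1))\phi_1$ and $\phi_2'=R(\bar{\mathbf n}(\epsilon_2))\phi_2$, and apply (2.2). The substitution $p=2\xi/\sqrt T-c$ shows that the Wigner transform which occurs is $2T^{-1/2}e(-cd)\Phi^*(c/\sqrt T,d/\sqrt T)$, where
$$\Phi^*(x,x')=\int\phi_1'(\xi)\overline{\phi_2'(\xi/T-x)}e(2\xi x')\,d\xi=\exp\Big(-\frac{\partial_x\partial_{x'}}{4\pi iT}\Big)\Big[\overline{\phi_2'(-x)}\,\widehat{\phi_1'}(x')\Big].$$

Expand this exponential, and the actions of $\mathbf n(\epsilon_1)$ and $\bar{\mathbf n}(\epsilon_2)$, by Taylor's formula. In the variables $x,x'$ all three generators are differential operators of order two. So each step gains $K^2/T\ll T^{-1/3}$.

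After sufficiently many steps the remainder is $O(T^{-A})$ in any prescribed Schwartz seminorm. It is negligible by Siegel's formula, because $\|f_j\|_\infty\ll K^{O(1)}$. Thus we may replace $\Phi^*$ by $KU_2(K\log x)U_1(K\log x')$ plus $K^3/T$ times a function of $(K\log x,K\log x')$ from a bounded family. In particular we may assume $x,x'>0$.

For $g=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ with $c,d>0$ we have
$$g\,\mathbf a(T)\mathbf n(\epsilon_1)\mathbf w=\mathbf n\Big(\frac ac\Big)\mathbf a\Big(\frac1{c^2T}\Big)\bar{\mathbf n}(\epsilon_1'),\qquad g\,\mathbf a(T^{-1})\bar{\mathbf n}(\epsilon_2)=\mathbf n\Big(\frac bd\Big)\mathbf a\Big(\frac1{d^2T}\Big)\bar{\mathbf n}(\epsilon_2'),$$
where $\epsilon_1'=-\epsilon_1-d/(cT)$ and $\epsilon_2'=\epsilon_2+c/(dT)$. Note that $a/c-b/d=1/(cd)$.

The nonzero $v$ with $\omega(v)\ne0$ are $v=(0,l)\gamma$, with $l\ge1$ prime to $N$ and $\gamma\in\mathbf n(\mathbf Z)\backslash\Gamma_0(N)$. We unfold the sum over $\gamma$. The invariant measure on $\mathbf n(\mathbf R)\backslash SL(2,\mathbf R)$ is a multiple of $dc\,dd$. Insert (2.4) and substitute $l\sqrt r\,(c,d)=\sqrt T(x,x')$. We get a nonzero constant times
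$$\sqrt{\frac Tr}\sum_{n\ne0}\frac{b(|n|)}{|n|}\iint\Phi^*(x,x')\,e\Big(\frac{rn}{Txx'}-Txx'\Big)\big(\bar{\mathbf n}(\epsilon_1')W\big)\Big(\frac{rn}{T^2x^2}\Big)\overline{\big(\bar{\mathbf n}(\epsilon_2')W\big)\Big(\frac{rn}{T^2x'^2}\Big)}dx\,dx'.$$

The two actions here are those of $\pi_1$ and $\pi_2$, and we expand them by Taylor's formula as well. The remainders have Sobolev norms $O(T^{-A})$, so their values at $y$ are $O(T^{-A}(1+|y|)^{-1})$. Hence they are negligible.

Only negative $n$ remain. Put $P=\sqrt{r|n|}/T$ and $xx'=Pe^{v/K}$. The phase becomes $-2TP\cosh(v/K)$. The amplitude is $K^2$ times a function of $(K\log x,v,K\log P)$ from a bounded family.

Apply stationary phase in $v$, with large parameter $T/K^2$. At $v=0$ the leading amplitude is $K^2P^{-1/2}U_2(K\log x)U_1(K\log(P/x))$. So the double integral equals
$$e\big(-2TP-\tfrac18\big)\,(2T)^{-1/2}K\,\Big(U_1*U_2+\frac{K^2}TV_1\Big)(K\log P).\qquad∎$$

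**4.3. Decay of matrix coefficients.**

**LEMMA 4.3.** *Let $F_1,F_2$ be smooth vectors of a genuine unitary representation of $Mp$ which satisfy (4.1). For $s\ge0$ the function $\varphi(s)=\langle\mathbf a(K^3e^s)F_1,F_2\rangle$ satisfies*
$$\varphi(s)\ll Ke^{-s/4},\qquad\varphi''(s)\ll K^2e^{-s/2}+Ke^{-s/4}.$$
*If $F_1$ has no component with $3/16\le\lambda<1/4$, then $\varphi(s)\ll K(1+s)e^{-s/2}$.*

*Proof.* By direct integral decomposition and Cauchy–Schwarz, it suffices to treat irreducible representations, uniformly in $\lambda$. The Casimir equation gives
$$\varphi''+\varphi'+\lambda\varphi=f,\qquad f(s)=K^{-3}e^{-s}\langle\mathbf a(K^3e^s)\mathsf XF_1,\mathsf YF_2\rangle\ll Ke^{-s}.\tag{4.2}$$
Also $\varphi^{(j)}\ll K^j$ for $j\le2$. We distinguish the two cases in (2.1).

Let $\lambda=\frac14+t^2\ge\frac3{16}$. Then
$$e^{s/2}\varphi(s)=\varphi(0)\cos ts+\big(\varphi'(0)+\tfrac12\varphi(0)\big)\frac{\sin ts}t+\int_0^s\frac{\sin t(s-s')}t\,e^{s'/2}f(s')\,ds'.$$
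Since $|\mathrm{Im}\,t|\le\frac14$, this gives both assertions on $\varphi$. If $\lambda\le1$, it also gives $\varphi'\ll Ke^{-s/4}$, and then $\varphi''\ll Ke^{-s/4}$ by (4.2). If $\lambda>1$, then (4.2) gives $\lambda\varphi(0)\ll K^2$, so $t\varphi(0)\ll K$. Differentiating the last display we obtain $\varphi'\ll Ke^{-s/2}$.

Let $\lambda=-a(a+1)$ with $a\ge\frac14$. The function $h=\varphi'+(a+1)\varphi$ is bounded and solves $h'-ah=f$. Hence
$$h(s)=-\int_s^\infty e^{a(s-s')}f(s')\,ds'\ll\frac{Ke^{-s}}{a+1}.$$
In particular $(a+1)\varphi(0)\ll K$. Solving for $\varphi$ gives $(a+1)\varphi\ll Ke^{-s}$, and so $\varphi'\ll Ke^{-s}$.

Thus $\varphi'\ll Ke^{-s/2}$ whenever $\lambda\notin[\frac3{16},1]$. Applying this to $K^{-1}\mathsf AF_1$ gives the remaining bound for $\varphi''$. ∎

**4.4. Bounds for the twisted sums.**

**LEMMA 4.4.** *(i) For fixed $r$ we have $S_{K,T}(V)\ll K^{-1}T^{-1/2}$.*

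*(ii) If $N=r=1$, then $S_{1,T}(V)\ll T^{-1}\log T$.*

*(iii) For every $\epsilon>0$ there is a nonzero smooth $V\ge0$, supported in $[-\epsilon,\epsilon]$, such that uniformly for rational $r$ in a compact subset of $(0,\infty)$,*
$$S_{1,T}(V)\ll q^{1/2}T^{-1}+q^{-1/2}.$$

*Proof.* We first write
$$V=\sum_{k\in\mathbf Z}(1+k^2)^{-1}U_k*U_k*U_k$$
with a bounded family $U_k$. To do so, choose $U\ge0$ with $U*U*U>0$ on the support of $V$. Expand $V/(U*U*U)=\sum c_ke(kv/L)$ on a long interval, and take $U_k(v)=((1+k^2)c_k)^{1/3}U(v)e(kv/L)$.

Apply Lemma 4.2 with both bump functions equal to $U_k$, with $\epsilon_1=\epsilon_2=0$, and with $Te^{v/K}$ in place of $T$. Integrate against $U_k(v)$ and sum over $k$ with the weights $(1+k^2)^{-1}$. For $K<2$, Lemmas 4.1 and 4.3 give (i). Together with Lemma 2.2 they give (ii).

If we integrate against $U_k''(v)$ instead, two integrations by parts give
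$$KS_{K,T}(V'')\ll K^{3/2}T^{-1}+K^{-1/4}T^{-1/2}+K^3T^{-1}|S_{K,T}(V_1)|.\tag{4.3}$$

Any $V$ can be written as $V_0''(v)+\frac12V^*(v/2)$, where $V^*$ is the combination of two fixed functions with $\int V^*=\int V$ and $\int vV^*=\frac12\int vV$. Repeat this with $V^*$, and put $K_j=2^{-j}K$. Then
$$KS_{K,T}(V)=\sum_{0\le j<J}K_jS_{K_j,T}(V_j'')+K_JS_{K_J,T}(V_J),\qquad1\le K_J<2,$$
where the $V_j$ form a bounded family.

Suppose that $KS_{K,T}(V)\ll T^\theta$ for all admissible $K$ and all bounded families. The last identity and (4.3) improve this to $T^{-1/2}+T^{\theta-1/3}$. Starting from the trivial value $\theta=1/3$, three steps prove (i).

For (iii), take $K=1$. Let $U_1,U_2,\eta$ be nonnegative bump functions supported near $0$, and put
$$\xi_{1,\mu}=\int\eta(x)\,\bar{\mathbf n}(x)\mathbf a(T)F_{1,\mu}\,dx,\qquad\xi_{2,\nu}=\int\eta(x')\,\mathbf n(x')\mathbf a(T^{-1})F_{2,\nu}\,dx'.$$
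With $D=1-xx'$ we have
$$\mathbf a(T)\mathbf n(-x')\bar{\mathbf n}(x)\mathbf a(T)=\bar{\mathbf n}\Big(\frac x{DT}\Big)\mathbf a(D^2T^2)\,\mathbf n\Big(-\frac{x'}{DT}\Big).$$
Lemma 4.2, applied with $DT$ in place of $T$, therefore gives
$$\sum_{\mu,\nu}C_{\mu\nu}\langle\xi_{1,\mu},\xi_{2,\nu}\rangle=c_Nr^{-1/2}S_{1,T}(V)+O(T^{-1}),\tag{4.4}$$
where $V(v)=\iint\eta(x)\eta(x')(U_1*U_2)(v-\log D)\,dx\,dx'$.

Next, $(\mathbf a(T)\xi_{2,\nu})(g)=\vartheta_\nu^{\phi_g}(g)$, where
$$\phi_g(p)=\phi_2(p)\int\eta(x)f_2(g\,\mathbf n(Tx))\,e(Txp^2)\,dx.$$
The form $f_2$ is bounded, and $\phi_2$ has compact support not containing $0$. Plancherel's theorem gives $\|\phi_g^{(j)}\|_2\ll T^{j-1/2}$, uniformly in $g$. So $\Phi_{\phi_g,\phi_g}(c,d)$ vanishes unless $c\ll1$, and it is $O(T^{-1}(1+|d|/T)^{-2})$. By (2.3) and Siegel's formula,
$$\sum_\nu\|\xi_{2,\nu}\|^2\ll\sqrt q\,(T^{-1}+q^{-1}).$$
Conjugation by $\mathbf w$ gives the same bound for the $\xi_{1,\mu}$. As $\|C\|\le N$, part (iii) follows from (4.4) by Cauchy–Schwarz. ∎

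## 5. Proofs of the theorems

**5.1. A special case of Theorem 1.1.** Let $\chi$ be a Paley–Wiener function. By the spectral theorem, (3.7), (2.2) and (3.5), $r^{-1/2}\mathcal S(\chi)$ equals
$$\frac1\iota\int_{\Gamma\backslash\mathbb H}\int_{\mathbb H}\frac{k(u)}{(1+u)^{1/4}}u_1(z)\overline{u_2(w)}\sum_{c,d}\omega(c,d)\,e\Big(-\frac{r(cz+d)(c\bar w+d)}\zeta\Big)d\mu_z\,d\mu_w.$$
This converges absolutely, since $k$ has compact support and the $u_j$ are cuspidal.

In the term $c=d=0$ we have a point-pair invariant of weight $0$. It multiplies $u_1$ by
$$4\pi\int_0^\infty k(u)(1+u)^{-1/4}F\big(\tfrac12+it_1,\tfrac12-it_1,1;-u\big)du.$$
The term vanishes unless $t_1=\pm t_2$. By (3.6) and (3.9) it equals the first term on the right of (1.2).

In the other terms, replace $\iota^{-1}\int_{\Gamma\backslash\mathbb H}$ by an integral over $SL(2,\mathbf Z)\backslash\mathbb H$ and an average over $\gamma\in\Gamma\backslash SL(2,\mathbf Z)$. Unfolding gives the integral over $z\in\mathbb H$, $0\le x'\le1$, $y'>0$ of the average of
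$$\frac{k(u)}{(1+u)^{1/4}}\sum_{l\ne0}\omega\big((0,l)\gamma^{-1}\big)u_1(\gamma z)\overline{u_2(\gamma w)}\,e(-rl^2/\zeta).$$
Integration over simultaneous real translations of $z$ and $w$ keeps only the products of Fourier terms with the same $m$. Lemma 6.1, with $\ell=rl^2$, now gives (1.2).

**5.2. The general case.** We may assume $\beta<3/4$. Fix $\delta>0$ with $(1+\delta)/2<\beta$, and put
$$\|\chi\|_A=\sup_{|\mathrm{Im}\,t|\le(1+\delta)/2}|\chi(t)|e^{-\pi|t|}(1+|t|)^A.$$
We claim that for a suitable $A$ and all $\chi$ satisfying $C_\beta$,
$$\mathcal K_\chi(n)\ll\|\chi\|_A\,|n|^{-1-\delta/3}\qquad(|n|\ge1).\tag{5.1}$$

In the strip we have $M(t)\ll e^{-\pi|t|}$ for large $|t|$. Its poles there are among $\pm i/4$, $-i/4\pm t_1$ and $i/4\pm t_2$, and it vanishes at $0$ and $\pm i/2$.

Fix a Paley–Wiener function which does not vanish at these poles. Multiplying it by an even polynomial of bounded degree, we obtain $\chi_0$ such that $(\chi-\chi_0)M$ is holomorphic. The coefficients of the polynomial are $O(\|\chi\|_A)$, so $\chi_0$ satisfies (5.1) by Lemma 6.1.

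For $\chi-\chi_0$, shifting the contour and using Mellin inversion shows that case (a) of Lemma 6.2 applies. Together with (3.2) this proves (5.1). Hence the right side of (1.2) converges absolutely and is $O(\|\chi\|_A)$.

If $\chi$ decays rapidly in its strip, truncating its Fourier transform smoothly gives Paley–Wiener functions that converge to $\chi$ uniformly on the smaller strip. Since $|\mathrm{Im}\,T_j|\le1/4$, Parseval's identity extends (1.2) to such $\chi$.

Apply this with $u_1=u_2$, with $(N,\omega,r)$ replaced by $(1,1,q)$, and with
$$\chi(t)=\cosh(\pi t)(t^2+4)^{-A}e^{-t^2/X}.$$
Every spectral term is nonnegative, and the right side is bounded as $X\to\infty$. By Fatou's lemma and Cauchy–Schwarz,
$$\mathcal S\big(\cosh(\pi t)(t^2+4)^{-A}\big)\ \text{converges absolutely}\tag{5.2}$$
for our original data. Finally, if $\chi$ satisfies $C_\beta$, then $\chi(t)e^{-t^2/X}\to\chi(t)$ in $\|\cdot\|_A$. Dominated convergence completes the proof of Theorem 1.1. ∎

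**5.3. Proof of Theorem 1.2.** The first assertion follows from Lemma 2.2. By linearity we may assume that $u_1,u_2$ are Hecke eigenforms. Then $\alpha(-n)$ is a constant multiple of $b(n)$ for $n>0$.

Let $\chi/\cosh\pi t$ run over a bounded set of even Schwartz functions. The terms with $n>0$ converge absolutely by (3.2). Since $M(0)=0$, case (b) of Lemma 6.2 holds for every $A$.

Split the terms with $n<0$ by a smooth partition of unity into the ranges $\sqrt{|n|}\asymp T=2^j$. By Lemma 6.2, the $j$th range contributes $j^{-3}T$ times a sum $S_{1,T}(V)$, plus a similar sum with the opposite phase. The functions $V$ lie in a bounded family, even with the factor $\Psi(n/X)$ included. Complex conjugation reverses the phase and interchanges the two forms, so Lemma 4.4 (ii) applies to both sums. Thus the $j$th range contributes $O(j^{-2})$.

Hence the limit exists. It defines a bounded, and therefore continuous, linear functional of the Schwartz function $\chi/\cosh\pi t$. The main term is also continuous, and so is $\mathcal S(\chi)$ by (5.2). Theorem 1.1 gives the identity when $\chi/\cosh\pi t$ is a Paley–Wiener function, and these functions are dense. ∎

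**5.4. Proof of Theorem 1.3.** After a vertical shift of $s$, we may assume that the central characters have finite order. By the functional equation and Stirling's formula, there is a real function
$$Z(t)=e^{i\theta(t)}L\big(\tfrac12+it,\pi_1\times\tilde\pi_2\big),\qquad\theta(t)=2t\log\frac t{2\pi e}+\frac t2\log Q+\theta_0+O(1/t).$$
We have $L_N(s)=P(s)L(s,\pi_1\times\tilde\pi_2)$, where $P(s)=\sum p_dd^{-s}$ is a Dirichlet polynomial with $p_1=1$, supported on $d\mid N^\infty$.

Take $V$ from Lemma 4.4 (iii), with arbitrarily small support. If $Q$ is a square, let $r=Q^{-1/2}$ and $K=T^{1/3}$.

Otherwise let $K=1$. The quadratic irrational $Q^{-1/2}$ has bounded partial quotients. So it has a convergent $r$ with denominator $\asymp\sqrt T$ and
$$|\log(r\sqrt Q)|\le1/(100T).\tag{5.3}$$
For each of the finitely many $d$ with $p_d\ne0$, the modulus $q$ attached to $r/d$ is then $\asymp T$.

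In both cases put $w(t)=t^{-3/2}V(K\log(t/2\pi T))$, so that $\int w\asymp K^{-1}T^{-1/2}$. It suffices to show that $Z$ changes sign on the support of $w$ for all large $T$.

*An upper bound.* A contour shift shows that for $t\asymp T$ and a large constant $B$,
$$L_N(\tfrac12+it)=\sum_nb(n)n^{-1/2-it}\exp(-nT^{-B})+O(T^{-10}).\tag{5.4}$$
Insert this in
$$I(r)=\int L_N(\tfrac12+it)\Big(\frac t{2\pi e}\Big)^{2it}r^{-it}w(t)\,dt.$$
The phase of the $n$th term is stationary at $t=2\pi\sqrt{rn}$. There its value is $-2t$ and its second derivative is $2/t$. Stationary phase, with large parameter $T/K^2$, gives
$$I(r)=\frac{e(1/8)}{2\sqrt{\pi r}}\,S_{K,T}\Big(V+\frac{K^2}TV_1\Big)+O(T^{-5}).$$

If $Q$ is a square, we apply Lemma 4.4 (i). Otherwise we apply part (iii) to $V$ and the trivial bound to $V_1$. In both cases $I(r/d)\ll\int w$ whenever $p_d\ne0$. Now
$$\sum_d\frac{\overline{p_d}}{\sqrt d}\,I(r/d)=e^{-i\theta_0}\int Z(t)\,|P(\tfrac12+it)|^2\,(r\sqrt Q)^{-it}\big(1+O(1/t)\big)w(t)\,dt.$$
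If $Z$ does not change sign, (5.3) therefore implies
$$\int|(PL_N)(\tfrac12+it)|\,w(t)\,dt=\int|Z||P|^2w\ll\int w.\tag{5.5}$$

*A lower bound.* We use a Riesz product. Let $\mathcal P$ be a fixed finite set of primes not dividing $N$. Put $\beta_p=b(p)/\sqrt p$ and
$$g(t)=\prod_{p\in\mathcal P}\frac{1+\frac14(\overline{\beta_p}\,p^{it}-\beta_p\,p^{-it})}{(1+\frac14|\beta_p|^2)^{1/2}}.$$
Each numerator has real part $1$ and imaginary part at most $|\beta_p|/2$ in absolute value. So $|g|\le1$.

Multiply out $PL_Ng$ using (5.4). The nonzero frequencies are bounded away from $0$, so they contribute $o(\int w)$ by repeated integration by parts. The terms of frequency zero give
$$\int(PL_N)(\tfrac12+it)\,g(t)w(t)\,dt=\Big(\prod_{p\in\mathcal P}\big(1+\tfrac14|\beta_p|^2\big)^{1/2}+o(1)\Big)\int w.$$
By (2.5) we can choose $\mathcal P$ so that the product exceeds the implied constant in (5.5). So (5.5) fails for all large $T$, and $Z$ changes sign. ∎

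## 6. On the kernel and the integral transform

**6.1. Computation of the kernel.**

**LEMMA 6.1.** *Let $\chi$ be a Paley–Wiener function, let $m\ne0$ and $\ell>0$, and let $W_j$ be as in Section 3.1. With $w=iy'$ we have*
$$\int_0^\infty\int_{\mathbb H}\frac{k(u)}{(1+u)^{1/4}}W_1(z)\overline{W_2(w)}\,e(-\ell/\zeta)\,d\mu_z\frac{dy'}{y'^2}=\mathcal K_\chi(m\ell).\tag{6.1}$$
*Moreover $\mathcal K_\chi(n)\ll|n|^{-A}$ for $|n|\ge1$.*

*Proof.* On the support of $k$ we have $y\asymp y'\asymp|\zeta|$. So the left side is
$$\ll\int_0^\infty(|m|y)^{-1/4}e^{-c(|m|y+\ell/y)}\frac{dy}y$$
for some $c>0$. Thus the last assertion follows from (6.1).

Put $g(v)=(4\pi^2)^{-1}\int\chi(t)\,t\tanh(2\pi t)v^{it}dt$. A contour shift gives $g(v)\ll\min(v,1/v)^{1/5}$. The integrand in (6.1) is $k\overline H\,\Phi_{z,w}(0,\sqrt\ell)W_1\overline{W_2}$. Insert (3.6) and (3.8), translate both points by $-\xi$, and substitute $-1/z,-1/w$ for $z,w$. We obtain
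$$\iint_{\mathbb H^2}(yy')^{3/4}g(y'/y)\,W_1(-1/z)\overline{W_2(-1/w)}\Big(\frac{2i}\zeta\Big)^{1/2}e\Big(-\frac{\ell z\bar w}\zeta\Big)d\mu_z\,d\mu_w.\tag{6.2}$$

These steps are justified because (6.2) converges absolutely, as we now check. Since $|\zeta|\le|z|+|w|$,
$$|e(-\ell z\bar w/\zeta)|=\exp\Big(-2\pi\ell\,\frac{|z|^2y'+|w|^2y}{|\zeta|^2}\Big)\le e^{-\pi\ell\min(y,y')}.$$
As $7/64<1/8$, we have $W_j(-1/z)\ll\min(1,(y/x^2)^\sigma)$ for some $\sigma>3/8$. Its norm in $L^{4/3}(dx)$ is therefore $O(y^{3/8})$. Using $|\zeta|\ge|x-x'|$ and the Hardy–Littlewood–Sobolev inequality, we bound (6.2) by
$$\iint(yy')^{1/8}|g(y'/y)|\,e^{-\pi\ell\min(y,y')}\frac{dy\,dy'}{yy'}<\infty.$$

Now write $v'=\sqrt\ell-v$ and use the Gaussian integral
$$(2i/\zeta)^{1/2}e(-\ell z\bar w/\zeta)=2\int_{\mathbf R}e(v^2z-v'^2\bar w)\,dv.$$
By (3.1), the integral over $x,x'$ of the factors in (6.2) that depend on them is
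$$2\sqrt{yy'}\int_{\mathbf R}B_1(-mv^2)B_2(-mv'^2)K_{it_1}(2\pi v^2y)K_{it_2}(2\pi v'^2y')e^{-2\pi(v^2y+v'^2y')}dv.$$
To justify this, insert $e^{-\epsilon(x^2+x'^2)}$ and let $\epsilon\to0$. For fixed $y$, the right side of (3.1) and its Gaussian convolutions are uniformly $O(|\eta|^{-1/4})$. So dominated convergence applies.

The remaining integral over $t,v,y,y'$ converges absolutely. Evaluating the integrals over $y$ and $y'$ by (3.4), with $s=\frac14\mp it$, gives
$$\int_{\mathbf R}\chi(t)M(t)\int_{\mathbf R}B_1(-mv^2)B_2(-mv'^2)\,|v|^{-1/2+2it}|v'|^{-1/2-2it}dv\,dt.$$
The substitution $v=\sqrt\ell\,x$ proves (6.1). ∎

**6.2. An estimate for the transform.**

**LEMMA 6.2.** *Define $\mathcal K$ by (1.1), with a smooth function $G$ in place of $G_\chi$. Suppose that $|(v\partial_v)^jG(v)|\le c_j\Omega(v+1/v)$ for all $j\ge0$, and that one of the following holds.*

*(a) $\Omega(R)=R^{-1-\delta}$ with $0<\delta<1$, and $\int_0^\infty G(v)v^{j-1}dv=0$ for $j=0,\pm1$.*

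*(b) $\Omega(R)=(\log R)^{-A}$ with $A>1$, and $\int_0^\infty G(v)v^{-1}dv=0$.*

*Then for $n<0$ and $\Lambda=4\pi\sqrt{|n|}\ge10$ we have*
$$\mathcal K(n)=\Lambda^{-1}\sum_\pm e^{\pm i\Lambda}\kappa_\pm(\Lambda),\qquad(\Lambda\partial_\Lambda)^k\kappa_\pm(\Lambda)\ll_k\Omega(\Lambda)\log\Lambda.$$
*Each implied constant is linear in finitely many $c_j$.*

*Proof.* Insert (3.3) at $y=\Lambda x$ and $y=\Lambda(1-x)$, and multiply out.

First consider the two terms $e^{\pm i\Lambda}h_1(\pm\Lambda x)h_2(\pm\Lambda(1-x))$. With $v=x/(1-x)$, they contribute to $\kappa_\pm$ the integral
$$\int_{\mathbf R}\varepsilon(v)\,p_1\Big(\pm\frac{1+1/v}\Lambda\Big)p_2\Big(\pm\frac{1+v}\Lambda\Big)G(|v|)\frac{dv}{|v|},$$
where $\varepsilon$ is constant on each half-line. Applying $(\Lambda\partial_\Lambda)^k$ replaces $p_1p_2$ by another compactly supported smooth function of the same two arguments. These arguments are $O(R/\Lambda)$, where $R=|v|+1/|v|$.

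The moment conditions allow us to subtract the Taylor polynomial of this function at the origin, of degree $1$ in case (a) and degree $0$ in case (b). The remainder is $O(\min(R/\Lambda,R^2/\Lambda^2))$ in case (a) and $O(\min(1,R/\Lambda))$ in case (b). Integration against $\Omega(R)\,dR/R$ over $R\ge2$ gives the required bound.

For the other terms use a smooth partition $1=\Psi_1(x)+\Psi_1(1-x)$, with $\Psi_1$ supported in $x\le2/3$. By symmetry it suffices to treat the first part, where $h_2^0(\Lambda(1-x))=0$. With $y=\Lambda x$, its contribution to $\kappa_\pm$ is
$$\int_{\mathbf R}\big(e^{\mp iy}h_1^0(y)+e^{\mp2iy}h_1(\mp y)\big)|y|^{-1/2}E(y,\Lambda)\,dy,$$
where
$$E(y,\Lambda)=\frac{\Lambda\,h_2(\pm(\Lambda-y))}{(\Lambda-y)^{1/2}}\,\Psi_1\Big(\frac y\Lambda\Big)\,G\Big(\frac{|y|}{\Lambda-y}\Big).$$
On the support we have $\Lambda-y\asymp\Lambda+|y|$. Hence $(y\partial_y)^j(\Lambda\partial_\Lambda)^kE\ll\Omega(2+\Lambda/|y|)$.

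The term with $h_1^0$ is therefore $O(\Omega(\Lambda))$. In the other term, three integrations by parts bound a smooth dyadic range $|y|\asymp Y\ge1$ by
$$Y^{-3}\,\Omega(2+\Lambda/Y)\ll Y^{-1}\Omega(\Lambda).$$
The same bounds hold after applying $(\Lambda\partial_\Lambda)^k$. Summing over $Y$ finishes the proof. ∎

## Index of notation

| Symbol | Section |
|---|---|
| $N,\omega,r,q,C_{\mu\nu},\vartheta_\mu,\alpha(n),\mathcal S(\chi),B_j,M,G_\chi,\mathcal K_\chi$ | 1.2 |
| Condition $C_\beta$ | 1.3 |
| $\mathbf a,\mathbf n,\bar{\mathbf n},\mathbf w,\mathsf A,\mathsf X,\mathsf Y,\vartheta_\mu^\phi,\Phi_{\phi_1,\phi_2}$ | 2.1 |
| $f_j,b(n),L_N$ | 2.3 |
| $\zeta,u,H(z,w),k(u)$ | 3.2 |
| $S_{K,T}(V),F_{1,\mu},F_{2,\nu}$ | 4 |
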